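\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{question}{Question}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\BK}{\mathbb K}
\newcommand{\p}{\mathbb P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CI}{\mathcal I}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sH}{\mathsf H}
\newcommand{\sS}{\mathsf S}
\newcommand{\Mbar}{\overline M}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tw}{\mathbf 1_{(2)}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\st}{st}
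\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[The Hilbert--Chow conjecture in all curve classes]{The Hilbert--Chow crepant resolution conjecture in all curve classes and in families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hilbert--Chow crepant resolution conjecture for every smooth projective surface, every genus and every curve class. The generating series of the Hilbert scheme are rational, and their poles lie in a finite set independent of the genus, the curve class and the insertions. The correspondence holds for virtual classes and in families of surfaces. It therefore also covers the reduced theory of $K3$ surfaces in classes of any divisibility. The proof exhibits the two theories as Galois conjugate parts of the Gromov--Witten theory of one master space.
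\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Fix a connected smooth complex projective surface $S$ and an integer $n\geq2$. The variety $X=S^n/\Sigma_n$ has two smooth crepant models,
\[
\sH=\Hilb_n(S)\xrightarrow{\ \rho\ }X\longleftarrow \sS=\Sym_n(S)=[S^n/\Sigma_n].
\]
Both cohomologies have bases indexed by weighted partitions $\mu$ of $n$ \cite{Nak,Gro}. With $\age(\mu)=n-\ell(\mu)$, there is an isometry
\begin{equation}\label{L}
L\colon H^*(\sH)\to H^*_{\mathrm{orb}}(\sS),\qquad \lambda_\sH(\mu)\mapsto i^{\age(\mu)}\lambda_\sS(\mu).
\end{equation}
The crepant resolution conjecture of Ruan \cite{Ruan} and Bryan--Graber \cite{BG} says that $L$ identifies the two Gromov--Witten theories. Nesterov \cite{N26} proved this for curves contracted by $\rho$. We remove the restriction on the curve class.

Let $q$ record the degree of a curve in $\sH$ with respect to $D=\mathrm c_1(\CO^{[n]})$. The simplest case of our result is the following.

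\begin{theorem}\label{ring}
For every $S$, the small quantum product of $\Hilb_n(S)$ can be specialised to $q=-1$, and $L$ is an isomorphism
\[
QH^*(\Hilb_n(S))|_{q=-1}\cong QH^*_{\mathrm{orb}}(\Sym_n(S))
\]
of algebras over the Novikov ring of $X$.
\end{theorem}

\subsection{All genera}
Let $\beta\in H_2(X,\BZ)$. We call $(g,k,\beta)$ \emph{stable} if $\beta\neq0$ or $2g-2+k>0$. A curve in $\sH$ has degree $(\beta,d)$ if its class maps to $\beta$ and its $D$-degree is $d$. Let $\tw$ be the unit class of the sector of transpositions. We set
\begin{align*}
\langle\lambda_1,\dots,\lambda_k\rangle^\sH_{g,\beta}(q)&=\sum_{d\in\BZ}\langle\lambda_1,\dots,\lambda_k\rangle^\sH_{g,(\beta,d)}\,q^d\in\BC(\!(q)\!),\\
\langle\lambda_1,\dots,\lambda_k\rangle^\sS_{g,\beta}(u)&=\sum_{m\geq0}\langle\lambda_1,\dots,\lambda_k,\underbrace{\tw,\dots,\tw}_m\rangle^\sS_{g,\beta}\,\frac{u^m}{m!}\in\BC[\![u]\!].
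\end{align*}

\begin{theorem}\label{main}
There is a finite set $\Pi\subset\p^1\setminus\{-1\}$, depending only on $S$ and $n$, with the following property. For all stable $(g,k,\beta)$ and all $\lambda_j\in H^*(\sH)$, the series $\langle\lambda_1,\dots,\lambda_k\rangle^\sH_{g,\beta}(q)$ is the expansion of a rational function with poles in $\Pi$, and
\[
\langle\lambda_1,\dots,\lambda_k\rangle^\sH_{g,\beta}(-e^{iu})=\langle L\lambda_1,\dots,L\lambda_k\rangle^\sS_{g,\beta}(u).
\]
\end{theorem}

Taking $\beta=0$ and $u=0$ recovers \cite[Theorem 3]{N26}, which our proof does not use. That paper has $-i$ in place of $i$ in \eqref{L}; the two choices are equivalent at $u=0$.

\subsection{Virtual classes and families}\label{families}
Let $\mathcal S\to Y$ be a smooth projective family of connected surfaces over a smooth connected quasi-projective variety. We use $\sH$, $\sS$ and $X$ for the relative versions of the spaces above, $I\sS$ for the inertia stack, and
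\[
M_{g,k,\beta}=\Mbar_{g,k}(X/Y,\beta)
\]
for the space of stable maps to fibres of $X$. Let $\st$ denote composition with the map to $X$, followed by forgetting all but the first $k$ markings and stabilising. Let $\ev$ be the evaluation at these $k$ markings. Define
\begin{align*}
\Omega^\sH_{g,k,\beta}(q)&=\sum_d q^d\,(\st,\ev)_*[\Mbar_{g,k}(\sH/Y,(\beta,d))]^\vir,\\
\Omega^\sS_{g,k,\beta}(u)&=\sum_m\frac{u^m}{m!}\,(\st,\ev)_*\Big(\prod_{j>k}\ev_j^*\tw\cap[\Mbar_{g,k+m}(\sS/Y,\beta)]^\vir\Big).
\end{align*}
The coefficients are Borel--Moore homology classes on $M_{g,k,\beta}\times_{X^k}\sH^k$ and $M_{g,k,\beta}\times_{X^k}(I\sS)^k$, respectively. The map $L$ is the pullback by a correspondence $\Lambda$ supported on $I\sS\times_X\sH$, see Section \ref{NG}.

\begin{theorem}\label{cycles}
There is a finite set $\Pi\subset\p^1\setminus\{-1\}$, depending only on $\mathcal S/Y$ and $n$, such that for all stable $(g,k,\beta)$ the series $\Omega^\sH_{g,k,\beta}(q)$ is rational with poles in $\Pi$, and
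\[
\Omega^\sH_{g,k,\beta}(-e^{iu})=\Lambda^{\otimes k}\,\Omega^\sS_{g,k,\beta}(u).
\]
\end{theorem}

For a $K3$ surface and $\beta\neq0$, both sides of Theorem \ref{main} vanish. Theorem \ref{cycles} gives the non-trivial statement.

\begin{corollary}\label{K3}
Let $S$ be a projective $K3$ surface, and let $\beta\neq0$ be an effective class of any divisibility. The reduced series of $\Hilb_n(S)$ are rational in $q$ and satisfy the identity of Theorem \ref{main} with the reduced series of $\Sym_n(S)$, for all $g$ and $k$.
\end{corollary}

\subsection{Methods}
We construct a smooth orbifold $W\to X$ with a $\BC^*$-action, whose general fibre is $\p^1$ and whose two extremal fixed components are $\sH$ and $\sS$. Localisation splits the Gromov--Witten theory of $W$ into blocks, one for each fixed component. Over the general point of $X$, the blocks of $\sH$ and $\sS$ correspond to the two roots of the quantum relation $p(p-t)=y$ of $\p^1$. The theory of $W$ is polynomial in the equivariant parameter $t$, and this forces the two blocks to be Galois conjugate. Semismallness of $\rho$ lets us discard all lower-order terms. The change of variables is then determined in codimension two, by a toric calculation. The other fixed components of $W$ are never described.

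Several of these ideas come from earlier work. The space $W$ is a birational cobordism in the sense of W{\l}odarczyk \cite{Wlo}. Fan and Lee \cite{FL} use polynomiality on a master space to constrain its fixed loci in all genera. Iritani \cite{Ir} obtains the quantum cohomologies of the ends of a master space from its equivariant quantum $D$-module. Components of the spectrum of quantum cohomology are used as birational invariants in \cite{KKPY}. Our graph sums are a version over $X$ of those of Givental \cite{Giv}; see \cite{Tel,PPZ} for the formalism and \cite{CGT,MM} for non-isolated fixed loci.

\subsection{Non-exceptional curve classes}
For $\BC^2$, the conjecture was proved in genus $0$ in \cite{OP,BG} and in all genera by Pandharipande and Tseng \cite{PT}. For projective surfaces and $\beta=0$, the ring isomorphism is due to Li and Qin \cite{LQ} when $S$ is simply connected, and the general case is \cite{N26}.

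Less was known for $\beta\neq0$. Wise \cite{Wis} treated $\Hilb_2(\p^2)$ in genus $0$. Nesterov \cite{N22} treated three-point genus $0$ invariants of toric del Pezzo surfaces, by reducing them to the GW/PT correspondence. In higher genus, that reduction needs the correspondence for families of relative threefolds. This goes beyond the results of \cite{Par,MR}; see \cite{ObP} for a discussion. Our argument does not involve sheaves on threefolds.

We do not determine the set $\Pi$. The formulas of \cite{OP} suggest an answer.

\begin{question}
Can $\Pi\setminus\{0,\infty\}$ be chosen to consist of solutions of $(-q)^j=1$ with $j\leq n$?
\end{question}

\subsection{Conventions}
We work in the setting of Section \ref{families}. Products, dimensions, tangent bundles, spaces of maps and virtual classes are relative to $Y$. The reader may take $Y$ to be a point. We write $H_*$ for the even part of Borel--Moore homology with complex coefficients. Orbifold virtual classes are the weighted ones of \cite{AGV,CCIT}, and $\psi$-classes are those of coarse curves. We allow rational torus weights and suppress the corresponding finite covers of $\BC^*$.

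\section{Preliminaries}

\subsection{Correspondences}
Let $V$ and $V'$ be Deligne--Mumford stacks, smooth over $Y$ and proper over $X$. We put
\[
\Corr(V,V')=H_*(V\times_XV').
\]
By Poincar\'e duality, its elements are cohomology classes on $V\times V'$ with support in $V\times_XV'$. They compose by convolution, and they define maps $H_*(M\times_XV)\to H_*(M\times_XV')$ for every $M\to X$; see \cite[\S2.7]{CG}.

Every finite subset of a fibre of $\mathcal S$ has a neighbourhood with an \'etale map to $\BC^2\times Y$ that is injective on the subset. Hence, \'etale locally on $X$, the diagram $\sH\to X\leftarrow\sS$ agrees with the one for the constant family $\BC^2$.

\subsection{Nakajima--Grojnowski correspondences}\label{NG}
We normalise the bases as in \cite[\S2]{N26}. For a partition $\mu$ with weights $\alpha_j\in H^*(S)$, a permutation $\sigma$ of type $\mu$ with centraliser $C(\sigma)$, and $\mathfrak z=|\Aut(\mu)|\prod\mu_j$,
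\[
\lambda_\sH(\mu)=\frac1{\mathfrak z}\prod_ja_{\mu_j}(\alpha_j)\cdot1,\qquad
\lambda_\sS(\mu)=\frac1{\mathfrak z}\sum_{\sigma'\in C(\sigma)}\sigma'^*\big(\textstyle\bigotimes_j\alpha_j\big).
\]
Let $B\subset\sH$ be the exceptional divisor. With all weights equal to $1$, we have $\lambda_\sH(2,1^{n-2})=B/2=-D$ and $\lambda_\sS(2,1^{n-2})=\tw$.

Let $V,V'\in\{\sH,I\sS\}$, and put $\age=0$ on $\sH$. The \emph{defect} of a class of complex dimension $j$ in $\Corr(V,V')$ is $2n-j-\age-\age'$. It is additive under composition.

\begin{lemma}\label{semismall}
Non-zero correspondences have non-negative defect. The defect zero part of $\Corr(I\sS,\sH)$ has a basis $\Lambda_\mu$ indexed by the partitions of $n$, with $\Lambda_\mu$ supported on the sector $\mu$. The sum $\Lambda=\sum\Lambda_\mu$ is invertible, and $\Lambda^*=L$ on each fibre over $Y$.
\end{lemma}

\begin{proof}
This is the argument of \cite{dCM}. The stratum $X_\nu\subset X$ of cycles of type $\nu$ has dimension $2n-2\age(\nu)$. Over it, the fibres of $\sH$ are irreducible of dimension $\age(\nu)$, by Brian\c con's theorem. The sector $\mu$ of $I\sS$ is finite over $X$. It has points over $X_\nu$ only if $\age(\mu)<\age(\nu)$ or $\mu=\nu$, and in the latter case it is bijective over $X_\nu$. So the part of $V\times_XV'$ over $X_\nu$ satisfies $\dim+\age+\age'\leq2n$, with equality on exactly one component.

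These components form a basis in defect zero. The one indexed by $\nu$ acts on the cohomology of a fibre through the Nakajima--Grojnowski summand of type $\nu$, where it matches the bases up to a non-zero constant \cite{dCM}. We can therefore scale the components so that $\Lambda^*=L$. A correspondence of defect zero is determined by its action, so the transpose of $\Lambda$ is its inverse.
\end{proof}

We need one structure constant to fix signs.

\begin{lemma}\label{join}
Let $\nu$ be obtained from $\mu$ by joining two parts. Let $\lambda_1=-D$, let $\lambda_2=\lambda_\sH(\mu)$ have all weights $1$, and let $\lambda_3=\lambda_\sH(\nu)$ have all weights $[\mathrm{pt}]$. Then $\langle\lambda_1,\lambda_2,\lambda_3\rangle^\sH_{0,0}(q)$ and $\langle L\lambda_1,L\lambda_2,L\lambda_3\rangle^\sS_{0,0}(u)$ are equal to the same non-zero constant.
\end{lemma}

\begin{proof}
The third class is supported over one point of $X$, and the curves lie in fibres over $X$. Both series are thus computed in an \'etale neighbourhood of that point, and we may replace $S$ by $\BC^2$. The first series is then a joining coefficient of the operator of \cite[Theorem 1]{OP}, which is non-zero and independent of $q$. It agrees with the second by \cite[\S3.3]{BG}.
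\end{proof}

\section{Graph sums}

\subsection{Theories}
Let $\BK\supset\BC$ be a field. A \emph{theory} on $V$ is a collection of $\Sigma_k$-invariant classes
\[
\Theta_{g,k,\beta}\in H_*(M_{g,k,\beta}\times_{X^k}V^k)\otimes\BK
\]
for all stable $(g,k,\beta)$ with $k\geq1$. We impose no axioms. Let $\bar\psi_j$ be the $\psi$-classes of $M_{g,k,\beta}$. Consider series
\[
A(z)=\sum_{j\geq0}A_jz^j,\qquad E(z_1,z_2)=\sum_{a,b\geq0}E_{ab}z_1^az_2^b,
\]
with $A_j\in\Corr(V,V')\otimes\BK$, $E_{ab}\in\Corr(V,V)\otimes\BK$ and $E_{ba}={}^tE_{ab}$. They define a theory $(A,E)\Theta$ on $V'$, as a sum over stable graphs whose vertices carry genera and effective classes of $X$. For each graph, we
\begin{itemize}
\item place $\Theta$ at the vertices,
\item cap with the supported class $E(\bar\psi,\bar\psi')$ at each edge,
\item apply $A(\bar\psi)$ at each leg,
\end{itemize}
then push forward by the gluing morphism and divide by the number of automorphisms. The sum is finite.

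Gluing preserves $\bar\psi$-classes. A composition of two such operations is therefore a sum over graphs with edges of two colours, and
\begin{equation}\label{group}
(A',E')(A,E)=\big(A'A,\ E+{}^tA(z_2)\,E'\,A(z_1)\big).
\end{equation}
In particular, $(A,E)$ is invertible if $A_0$ is. We abbreviate $(A_0,0)\Theta$ to $A_0\Theta$.

\subsection{Leading terms}
Let $V\in\{\sH,I\sS\}$. The \emph{defect} of a class of dimension $j$ on $M_{g,k,\beta}\times_{X^k}V^k$ is
\[
(2n-3)(1-g)+k-K_X\cdot\beta-j-\sum_{l=1}^k\age_l .
\]
The classes $\Omega^\sH$ and $\Omega^\sS$ have defect zero. If a theory has no terms of negative defect, its defect zero part $\Theta^\circ$ is its \emph{leading term}. We use the same notation for correspondences.

\begin{lemma}\label{lead}
Let $V,V'\in\{\sH,I\sS\}$. If $\Theta$ has leading term $\Theta^\circ$, then $(A,E)\Theta$ has leading term $A_0^\circ\Theta^\circ$.
\end{lemma}

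\begin{proof}
A leg term $A_j\bar\psi^j$ raises the defect by $j$ plus the defect of $A_j$. An edge term $E_{ab}$ raises it by $a+b+1$ plus the defect of $E_{ab}$. Now apply Lemma \ref{semismall}.
\end{proof}

\subsection{Splitting}
Let $V$ be arbitrary again, with a distinguished class $1\in H^0(V)$. Since $M_{0,k,0}=\Mbar_{0,k}\times X$, we have
\[
\Theta_{0,k,0}\in H^*(\Mbar_{0,k})\otimes H_*(V\times_X\dots\times_XV)\otimes\BK .
\]
Let $\theta_k$ be the component in $H^0(\Mbar_{0,k})$. Inserting $1$ at $k-2$ markings gives $\vartheta_k\in\Corr(V,V)\otimes\BK$. We call $\Theta$ \emph{non-degenerate} if all $\vartheta_k$ are invertible.

Suppose $V=V_1\sqcup V_2$. A component of a theory is \emph{mixed} if it has markings in both $V_1$ and $V_2$. The theory is \emph{split} if all mixed components vanish.

\begin{lemma}\label{split}
Let $\Theta$ be split and non-degenerate, and let $\Omega=(A,E)\Theta$ with $A_0=\id$.
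\begin{enumerate}
\item If $\Omega$ is split, then $A$ and $E$ are block diagonal.
\item Suppose that $\Omega$ and all $\vartheta_k^{-1}$ are defined over a $\BC$-subalgebra $\CB\subset\BK$. Then $(A',E')\Theta$ is defined over $\CB$ for some block diagonal pair $(A',E')$ with $A'_0=\id$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $A_j$ weight $j$ and $E_{ab}$ weight $a+b+1$. A term of $\Omega_{0,k,0}$ of total weight $j$ has degree at least $2j$ in $H^*(\Mbar_{0,k})$. Suppose that the off-diagonal coefficients of weight less than $j$ vanish. A mixed term of degree $2j$ then contains exactly one coefficient of positive weight. This coefficient is off-diagonal of weight $j$, and the vertices contribute the classes $\theta$. We use two mixed components, with $k\geq j+3$.

First, put one marking in $V_2$ and $k-1$ in $V_1$. An off-diagonal edge would need two markings on each side, so only the first leg contributes. Insert $1$ at all but the first two markings. The result is the corresponding block of
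\[
\psi_1^j\otimes A_j\vartheta_k,\qquad\text{and }\psi_1^j\neq0 .
\]
The same holds with $V_1$ and $V_2$ exchanged.

Second, put $k$ markings in each of $V_1$ and $V_2$. Only the one-edge graph separating them contributes. Let $\iota$ be its gluing morphism. Inserting $1$ at all but one marking on each side gives the off-diagonal block of
\[
\sum_{a+b=j-1}\iota_*(\psi^a\psi'^b)\otimes\vartheta_{k+1}E_{ab}\vartheta_{k+1}.
\]
The classes $\iota_*(\psi^a\psi'^b)$ are linearly independent, because their pullbacks $-(\psi+\psi')\psi^a\psi'^b$ to $\Mbar_{0,k+1}\times\Mbar_{0,k+1}$ are.

Thus the off-diagonal coefficients of weight $j$ are obtained from mixed components of $\Omega$ by $\BC$-linear operations and composition with the $\vartheta_k^{-1}$. Induction on $j$ proves (1).

For (2), use \eqref{group} and induction on the weight to write $(A,E)=\mathsf g\,\mathsf g'$, where $\mathsf g'$ is block diagonal, both factors have constant term $\id$, and all positive weight coefficients of $\mathsf g$ are off-diagonal. The theory $\Theta'=\mathsf g'\Theta$ is split and has the same $\vartheta_k$. Let $\mathsf g_j$ be the truncation of $\mathsf g$ to weights less than $j$, and assume it is defined over $\CB$. Then so is
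\[
\mathsf g_j^{-1}\Omega=(\mathsf g_j^{-1}\mathsf g)\Theta'.
\]
The pair $\mathsf g_j^{-1}\mathsf g$ is trivial in weights less than $j$ and agrees with $\mathsf g$ in weight $j$. By the previous paragraph, these coefficients are defined over $\CB$. Hence $\mathsf g$ and $\Theta'=\mathsf g^{-1}\Omega$ are defined over $\CB$.
\end{proof}

\section{Master space}

\subsection{Local model}
Let $W_{\mathrm{loc}}$ be the toric stack with coordinates and weights
\[
\begin{array}{ccccc}a_1&a_2&a_3&x_0&x_\infty\\\hline 1&1&-2&2&0\\0&0&0&1&1\end{array}
\]
and unstable locus $\{a_1=a_2=x_0=0\}\cup\{x_0=x_\infty=0\}\cup\{a_3=x_\infty=0\}$. Let $\BC^*$ scale $x_0$. The functions $a_1^2a_3$, $a_1a_2a_3$, $a_2^2a_3$ and $x=x_0a_3/x_\infty$ identify its coarse space with the blow-up of $(\BC^2/\pm1)\times\p^1$ at the reduced point $(0,0)$. The divisor $x_0=0$ is $T^*\p^1$, and the divisor $x_\infty=0$ is $[\BC^2/\pm1]$.

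\subsection{Construction}
Let $X'\subset X$ be the open set of cycles with at least $n-1$ distinct points. It has transversal $A_1$-singularities. Let $\BC^*$ act on $X\times\p^1$ by scaling the coordinate $x$ of $\p^1$.

\begin{proposition}\label{master}
There is a Deligne--Mumford stack $W$, smooth over $Y$, with a $\BC^*$-action and an equivariant proper birational morphism $W\to X\times\p^1$, projective on coarse spaces, such that
\begin{enumerate}
\item over $\p^1\setminus\{0\}$, it is $\sS\times(\p^1\setminus\{0\})$;
\item it contains the total space of $\CO_\sH(-B)$, with the scaling action, as an open substack;
\item \'etale locally over $X'$, it is $W_{\mathrm{loc}}\times\BC^{2n-2}\times Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
The bundle $\CO(-B)=(\det\CO^{[n]})^{\otimes2}$ is very ample over $X$, by the Grassmannian embedding of the Hilbert scheme of an affine surface. So $\sH$ is the blow-up of the ideal $\CI=\rho_*\CO(-B)$, and $\CI\CO_\sH=\CO(-B)$. Let $W_0$ be the normalised blow-up of $X\times\p^1$ at $\CI+(x)$.

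The open set where $\CI$ generates the exceptional ideal has charts $\CO_X[\CI/f][x/f]$ with $f\in\CI$. It is therefore the total space of $\CO_\sH(-B)$. Let $U$ be its union with the preimages of $X'$ and of $\p^1\setminus\{0\}$. Then $U$ has quotient singularities. Its canonical smooth stack $\mathcal U$, which has no stabilisers in codimension one, satisfies (1)--(3). The complement $W_0\setminus U$ lies in the locus $x=\CI/x=0$ of the remaining chart. It is thus finite over $X\setminus X'$ and has codimension at least two.

It remains to extend $\mathcal U$ over $W_0$. Write $\mathcal U=[P/G]$, where $P$ is the frame bundle of $\mathcal U$ and $G=\mathrm{GL}_{2n+1}$. Then $P$ is affine over $U$. The isotypic components of its coordinate algebra are reflexive, so they extend canonically to coherent sheaves on $W_0$. Choose finitely many representations whose components generate the algebra for the surface $\BC^2$, and hence for every family. Let $\overline P\to W_0$ be the spectrum of the algebra generated by their extensions. Then $[\overline P/G]\to W_0$ is a good moduli space, and all points over $U$ are properly stable.

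By Edidin--Rydh \cite[Theorem 2.11]{ER}, which extends Kirwan's partial desingularisation, a canonical sequence of saturated blow-ups turns such a stack into one with finite inertia. It does not change the stable locus, and the new coarse space is projective over $W_0$. Let $W$ be the functorial resolution \cite[Theorem 3.36]{Kol} of the result. Both procedures commute with smooth base change on $W_0$. Hence the $\BC^*$-action lifts. For the same reason, $W$ is \'etale locally on $X$ a product with $Y$, so it is smooth over $Y$.
\end{proof}

Let $F\subset W$ be the fixed locus and $N$ its normal bundle. Both $\sH$ and $\sS=\sS\times\{\infty\}$ are connected components of $F$. Writing $t$ for the equivariant parameter,
\[
\mathrm c_1(N|_\sH)=t+2D,\qquad \mathrm c_1(N|_\sS)=-t .
\]
Over the smooth locus $X^{\mathrm{sm}}$, we have $W=X^{\mathrm{sm}}\times\p^1$. A curve in $W$ is \emph{vertical} if it is contracted in $X$.

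\subsection{Coefficients}\label{coeff}
Let $\CE\subset W$ be the closure of the exceptional divisor over $X'$. It restricts to $B$ on $\sH$ and to $a_3=0$ in the local model. All other exceptional divisors are disjoint from $\mathcal U$. Since $X\times\p^1$ is $\mathbb Q$-factorial, there is a divisor
\[
n_0\,\sS-n_1\CE-\CE',\qquad n_0>n_1>0,
\]
which is ample over $X$, with $\CE'$ disjoint from $\mathcal U$. To a curve class $\alpha$ on $W$ we attach the monomial
\[
Q^\alpha=y^{\sS\cdot\alpha}\,\eta^{-\CE\cdot\alpha}\,\xi^{-\CE'\cdot\alpha}.
\]
The exponent of $y$ is the degree over $\p^1$. The other two exponents lie in $\frac1{n_2}\BZ$ for a fixed $n_2$.

Consider the monomials $t^jy^e\eta^b\xi^c$ with $j,e\in\BZ$ and $b,c\in\frac1{n_2}\BZ$, and put $v=n_0e+n_1b+c$. Let $\CR$ be the domain of complex series which have only finitely many monomials with $v\leq C$, for every $C$. Let $\fm\subset\CR$ be the set of series supported in $v>0$, and let $\CR_0\subset\CR$ be the subring of series supported in $j,e\geq0$. By ampleness, a sum over the effective $\alpha$ lying over a fixed $\beta$, with coefficients in $\BC[t]$, belongs to $\CR_0$. We set
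\[
\BF=\operatorname{Frac}(\CR_0)\ \subset\ \BK=\overline{\operatorname{Frac}(\CR)}.
\]
The equation $p(p-t)=y$ has two roots in $\CR$,
\[
p_+=t+y/t+\cdots,\qquad p_-=-y/p_+.
\]
Both $w:=\eta/p_+$ and $p_-/\eta$ lie in $\fm$.

\begin{lemma}\label{series}
The root $p_+$ does not belong to $\BF$. For every non-zero $\delta\in\CR_0[p_+]$, all elements of $\BC(\!(w)\!)\cap\CR_0[p_+,\delta^{-1}]$ are rational functions of $w$, with poles in a finite set depending only on $\delta$.
\end{lemma}

\begin{proof}
Rewrite series in the monomials $p_+^jy^e\eta^b\xi^c$, using $t=p_+-y/p_+$. Elements of $\CR_0[p_+]$ are then supported in $j+e\geq0$. Hence they have finitely many monomials below any bound for the grading
\[
v'=v+n_1(j+e),\qquad\text{which satisfies }v'(w)=0 .
\]
Let $\delta_0$ be the part of $\delta$ of lowest $v'$-degree. Suppose that $\varphi\in\BC(\!(w)\!)$ and $\delta^l\varphi\in\CR_0[p_+]$. Then $\delta_0^l\varphi$ is a $v'$-homogeneous part of $\delta^l\varphi$, so it is a Laurent polynomial. Substitute $\eta=wp_+$ and give generic complex values to $p_+$, $y$, $\xi$ and their roots. This turns $\delta_0$ into a fixed non-zero Laurent polynomial in $w^{1/n_2}$, and the second claim follows.

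If $p_+\in\BF$, apply the same argument to $\CR_0$, in the original monomials and with the grading $v+n_0j/2$. It shows that $\sqrt{1+4y/t^2}$ is a rational function of $y/t^2$, which is false.
\end{proof}

\section{Maps to the master space}

\subsection{Localisation}
Define
\[
\Omega^W_{g,k,\beta}=\sum_{\alpha\mapsto\beta}Q^\alpha\,(\st,\ev)_*[\Mbar_{g,k}(W,\alpha)]^\vir .
\]
The coefficients lie in the equivariant homology of $M_{g,k,\beta}\times_{X^k}(IW)^k$, which is a finitely generated $\BC[t]$-module. The localisation theorem maps this module to $H_*(M_{g,k,\beta}\times_{X^k}(IF)^k)[t^{\pm1}]$, and the powers of $t$ in the image are bounded below. Therefore
\begin{equation}\label{poly}
\Omega^W\text{ is a theory on }IF\text{ defined over }\CR_0[t^{-1}]\subset\BF .
\end{equation}

For a vertical class $\alpha\neq0$, let $\mathcal T_\alpha$ be the part of the fixed locus of $\Mbar_{0,1}(W,\alpha)$ where the cotangent line at the marking has non-zero weight. Put
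\[
T(z)=\sum_\alpha Q^\alpha\,\mathrm e(N_{IF/IW})\,\ev_*\frac{[\mathcal T_\alpha]^\vir}{\mathrm e(N^\vir)(-z-\psi)}\in H^*(IF)\otimes\fm[\![z]\!],
\]
where $\ev$ is composed with the involution of $IF$. Let $\pi$ and $f$ denote the universal curve and map. We define a theory on $IF$ by
\begin{equation}\label{Theta}
\Theta_{g,k,\beta}=\sum_{m,\ \alpha\mapsto\beta}\frac{Q^\alpha}{m!}(\st,\ev)_*\Big(\prod_{j>k}\ev_j^*T(\psi_j)\cap\frac{[\Mbar_{g,k+m}(F,\alpha)]^\vir}{\mathrm e(R\pi_*f^*N)}\Big).
\end{equation}
It is split for every partition of the set of components of $F$. We write $\Theta^\sH$ and $\Theta^\sS$ for its blocks on $\sH$ and $I\sS$. It is also non-degenerate, with $1$ the unit of the untwisted sector. Indeed, modulo $\fm$, the class $\vartheta_k$ is the involution of $IF$ divided by $\mathrm e(N_{IF/IW})$.

\begin{proposition}\label{loc}
We have $\Omega^W=(A,E)\Theta$ for a pair $(A,E)$ with coefficients in $\CR$ and with $A_0$ invertible.
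\end{proposition}

\begin{proof}
We apply virtual localisation \cite{GP}. Let $C\to W$ be a fixed stable map. A component of $C$ on which the torus acts trivially maps to $F$; we call it fixed. Any other component is rational, has at most two special points and covers an orbit closure. It is vertical, so $\st$ contracts it.

Call a connected component of the union of the fixed components a \emph{body} if $\st$ does not contract it to a point. The rest of $C$ is a disjoint union of vertical rational trees contracted by $\st$. Each tree is of one of three kinds:
\begin{itemize}
\item a tail, attached to a body at one point and carrying no marking;
\item a leg, attached at one point and carrying one marking;
\item a bridge, attached at two points and carrying no marking.
\end{itemize}
At an attaching point, the cotangent line of the tree has non-zero weight, since otherwise the adjacent component would belong to the body. These nodes therefore persist in the fixed locus. The bodies, bridges and markings form a stable graph over $X$. Conversely, bodies and fixed trees with non-zero weights at the attaching points glue, along any stable graph, to a fixed stable map.

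The fixed locus is thus a disjoint union of fibre products over $IF$ of spaces of bodies and spaces of trees, divided by the symmetries of the graph and of the tails. By the normalisation sequence, the localised virtual class is the product of the localised classes of the pieces, with a factor
\[
\frac{\mathrm e(N_{IF/IW})}{-\psi-\psi'}
\]
at each attaching node. We expand this factor in the class $\psi$ of the body. The sum over tails gives $T(\psi)$. The two ends of a leg or a bridge have the same image in $X$. The sums over legs and bridges therefore give series
\[
\widetilde A(\psi)\equiv\id,\qquad\widetilde E(\psi_1,\psi_2)\equiv0\pmod\fm
\]
with coefficients in $\Corr(IF,IF)\otimes\CR$. The term $\id$ accounts for markings on bodies.

We now have a graph sum of the required form, except that the half-edges carry the classes $\psi$ of $\Mbar_{g,k+m}(F,\alpha)$ instead of $\bar\psi$. We convert them as in the comparison of descendents and ancestors \cite{KM}, \cite[Appendix 2]{CoG}. The difference $\psi_j-\bar\psi_j$ is the virtual divisor where the $j$-th marking lies on a vertical rational tail containing no other of the first $k$ markings. Use the identity
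\[
\psi^a=\bar\psi^a+\sum_{b+c=a-1}\psi^b\bar\psi^c(\psi-\bar\psi)
\]
and the splitting axiom. An insertion $h(\psi)$ becomes $[\mathsf s(\bar\psi)h(\bar\psi)]_+$, where $[\ ]_+$ discards negative powers and $\mathsf s(z)=\id+\sum_b\mathsf s_bz^{-b-1}$. Here $\mathsf s_b$ is given by vertical genus $0$ maps to $F$ with two markings, $\psi^b$ at the first, and any number of insertions of $T$. It is a correspondence over $X$ with coefficients in $\fm$, and it tends to zero as $b\to\infty$. Applying this at every half-edge turns $(\widetilde A,\widetilde E)$ into a pair $(A,E)$ with $A_0\equiv\id$ modulo $\fm$.
\end{proof}

\subsection{The $J$-function of the local model}
Let
\[
J(z)=1+\sum_{\alpha\neq0} Q^\alpha\ev_*\frac{[\Mbar_{0,1}(W_{\mathrm{loc}},\alpha)]^\vir}{z(z-\psi)} .
\]
Let $J_+$ and $J_-$ be its restrictions to $T^*\p^1$ and $[\BC^2/\pm1]$, with each coefficient expanded at $z=0$. Their values lie in $\BC[h]/h^2$ and $\BC[\mathbf 1_{1/2}]/\mathbf 1_{1/2}^2$. Here $h$ is the class of $a_1=0$, and $\mathbf 1_{1/2}$ is the unit of the twisted sector.

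\begin{lemma}\label{J}
The series $z\log J_\pm$ are regular at $z=0$. Their values there have the form $c_\pm+\tau_\pm$, with $c_\pm\in\fm$ and
\[
\tau_+=\log(t^2q_+/\eta^2)\,h,\qquad\tau_-=u_-\mathbf 1_{1/2},
\]
where $q_+,u_-\in\fm$ are determined by
\begin{equation}\label{mirror}
\frac{(1+q_+)^2}{q_+}=\frac{p_+^2}{\eta^2},\qquad 2\sin\frac{u_-}2=\frac{p_-}{\eta}.
\end{equation}
\end{lemma}

\begin{proof}
Put $(x)_c=\prod_{b\leq c}(x+bz)\big/\prod_{b\leq0}(x+bz)$, where $b$ runs over $c+\BZ$. The $I$-function of $W_{\mathrm{loc}}$ is
\[
I=\sum_{\substack{2d,\,e\in\BZ\\ e\geq0,\ e+2d\geq0}}\frac{\eta^{2d}y^e\,\mathbf 1_{\langle-d\rangle}}{(h)_d^2\,(-2h)_{-2d}\,([x_0])_{e+2d}\,([x_\infty])_e}.
\]
The mirror theorem for semi-projective toric stacks \cite[Theorem 31]{CCIT} says that $-zI(-z)$ lies on the Lagrangian cone. We may restrict its equivariant parameters to our $\BC^*$, because the evaluation maps are proper. The term $(d,e)\neq0$ is homogeneous of degree $-2d-2e\leq-1$. In case of equality it lies in the sector of age one. Hence $I=1+O(z^{-2})$, and so $I=J$.

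For $m\geq0$, define
\[
G_m(t)=\sum_{e\geq0}\frac{y^e}{e!\,z^e\prod_{b=1}^{e+m}(t+bz)} .
\]
On $T^*\p^1$ we have $[x_0]=t+2h$ and $[x_\infty]=0$. On $[\BC^2/\pm1]$ we have $h=[x_0]=0$ and $[x_\infty]=-t$. This gives
\begin{align*}
J_+&=G_0(t+2h)+\frac hz\sum_{d\geq1}\frac1d\binom{2d}d\eta^{2d}G_{2d}(t),\\
J_-&=G_0(-t)+\frac{\mathbf 1_{1/2}}z\sum_{m\text{ odd}}\frac{\big(\frac12\cdot\frac32\cdots\frac{m-2}2\big)^2}{m!}\Big(\frac y\eta\Big)^mG_m(-t).
\end{align*}

We have $G_{m-1}=(t+mz)G_m+yG_{m+1}$. The resulting continued fraction shows that $G_m/G_{m-1}$ is regular at $z=0$, with value $1/p_+$. Moreover, $zy\partial_y\log G_0=yG_1/G_0$. So $z\log G_0$ is regular at $z=0$, and its value $c(t)$ satisfies $y\partial_yc=y/p_+$. Differentiating $p_+(p_+-t)=y$ gives $\partial_t(y/p_+)=-y\partial_y\log p_+$. Hence $\partial_tc=-\log(p_+/t)$. Since $p_+(-t)=-p_+(t)$, we obtain
\begin{align*}
\tau_+&=\Big(-2\log\frac{p_+}t+\sum_{d\geq1}\frac1d\binom{2d}dw^{2d}\Big)h,\\
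\tau_-&=\sum_{m\text{ odd}}\frac{\big(\frac12\cdots\frac{m-2}2\big)^2}{m!}\Big(\frac{p_-}\eta\Big)^m\mathbf 1_{1/2}=2\arcsin\Big(\frac{p_-}{2\eta}\Big)\mathbf 1_{1/2}.
\end{align*}
Finally, $q=x\exp\big(\sum_{d\geq1}\frac1d\binom{2d}dx^d\big)$ is the inverse series of $x=q/(1+q)^2$.
\end{proof}

\subsection{Leading terms of the two blocks}

\begin{proposition}\label{blocks}
There are $r_\pm\in1+\fm$ such that $\Theta^\sH$ and $\Theta^\sS$ have leading terms
\[
t^{g-1}r_+^{2-2g-k}\,\Omega^\sH_{g,k,\beta}(q_+)\qquad\text{and}\qquad(-t)^{g-1}r_-^{2-2g-k}\,\Omega^\sS_{g,k,\beta}(u_-).
\]
\end{proposition}

\begin{proof}
We first compute $T$ on $\sH$ and $I\sS$ modulo classes of complex orbifold degree at least two. The series $T$ is defined by vertical genus $0$ curves, so it is compatible with \'etale base change on $X$ and with products by smooth varieties. Over $X^{\mathrm{sm}}$ it is a multiple of $1$. Its degree one part is therefore a multiple of $D$, respectively $\tw$. By Proposition \ref{master}(3), both coefficients can be read off from $W_{\mathrm{loc}}$, where $D$ and $\tw$ become $h$ and $\mathbf 1_{1/2}$.

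In the localisation formula for $-zJ_\pm(-z)+z$, the fixed loci other than $\mathcal T_\alpha$ contribute only negative powers of $z$. By Lemma \ref{J}, we can write $J_\pm=e^{(c_\pm+\tau_\pm)/z}R_\pm(z)$, where $R_\pm$ is a power series congruent to $1$ modulo $\fm$. Thus, to the stated order,
\[
T(z)-z=\big[-z\,e^{-(c_\pm+\tau_\pm)/z}R_\pm(-z)\big]_+ .
\]

The twisting class in \eqref{Theta} and the morphism $(\st,\ev)$ are compatible with forgetting an extra untwisted marking. So the string, dilaton and divisor equations hold for the extra markings. The string equation says that \eqref{Theta} is constant along the flow $\dot T=[T/z]_+-1$. We may therefore replace $T$ by $T'$, where $T'-z=[e^{c_\pm/z}(T-z)]_+$. To the stated order, $T'-z=(\tau_\pm-z)R_\pm(-z)$. Let $r_\pm$ be the coefficient of $1$ in $R_\pm(0)$. Then
\[
T'(z)=r_\pm\tau_\pm+(1-r_\pm)z+\big(\text{terms }z^a\lambda\text{ with }a+\deg_\BC\lambda\geq2\big).
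\]

An insertion $z^a\lambda$ raises the defect by $a+\deg_\BC\lambda-1$. Hence no negative defect occurs, and only the first two summands affect the leading term. The defect zero part of $Q^\alpha/\mathrm e(R\pi_*f^*N)$ is $t^{g-1}(\eta/t)^{2d}$ on $\sH$ and $(-t)^{g-1}$ on $\sS$. By the dilaton equation, the summand $(1-r_\pm)z$ multiplies a term with $m$ insertions of $r_\pm\tau_\pm$ by $r_\pm^{2-2g-k-m}$. This proves the formula for $\sS$. On $\sH$, the divisor equation for $\tau_+$ turns $(\eta/t)^{2d}$ into $q_+^d$.
\end{proof}

\section{Conjugation}

An automorphism $\gamma$ of $\BK$ over $\BF$ is a \emph{swap} if $\gamma(p_+)=p_-$. Swaps exist by Lemma \ref{series}. They need not be continuous. They nevertheless act on theories and commute with graph sums, since the homology groups are finite-dimensional and the sums are finite.

\subsection{Idempotents}
Let $\mathrm{pr}_\sH,\mathrm{pr}_\sS\in\Corr(IF,IF)$ be the projectors onto $\sH$ and $I\sS$. With $A_0$ as in Proposition \ref{loc}, put
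\[
P_\sH=A_0\,\mathrm{pr}_\sH\,A_0^{-1},\qquad P_\sS=A_0\,\mathrm{pr}_\sS\,A_0^{-1}.
\]

\begin{lemma}\label{idem}
Every swap $\gamma$ satisfies $\gamma(P_\sH)=P_\sS$.
\end{lemma}

\begin{proof}
Let $\omega=\Omega^W_{0,3,0}=A_0^{\otimes3}\theta_3$. Write $P^{(j)}$ for the action of $P$ at the $j$-th marking, and define
\[
\CA=\{P\in\Corr(IF,IF)\otimes\BK\ :\ P^{(1)}\omega=P^{(2)}\omega=P^{(3)}\omega\}.
\]
By \eqref{poly}, this space is preserved by $\gamma$. By non-degeneracy, $P$ is determined by $P^{(1)}\omega$. For $P,R\in\CA$,
\[
(PR)^{(1)}\omega=P^{(1)}R^{(2)}\omega=R^{(2)}P^{(3)}\omega=P^{(3)}R^{(1)}\omega=(RP)^{(1)}\omega ,
\]
and the second expression also equals $(RP)^{(2)}\omega$. So $\CA$ is a commutative algebra. It contains $P_\sH$ and $P_\sS$, because $\Theta$ is split.

We claim that these idempotents are primitive in $\CA$. After conjugation by $A_0$, a summand of one of them is an idempotent $P\in\Corr(V,V)\otimes\BK$, with $V=\sH$ or $V=I\sS$, such that $P^{(1)}\theta_3=P^{(3)}\theta_3$ on $V$. Take leading terms and insert $1$ at the third marking. By Proposition \ref{blocks} and the unit axiom, this insertion turns $\theta_3^\circ$ into a non-zero multiple of the diagonal. Since $P^\circ$ preserves orbifold degrees, $(P^\circ)^*1=c\cdot1$ for some $c\in\BK$. We obtain $P^\circ=c\cdot\id$. Then $P-c\cdot\id$ has positive defect and is nilpotent, so $P$ is $0$ or $\id$. This proves the claim.

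Now restrict to a point of $X^{\mathrm{sm}}$. There $\omega$ is the three-point function of $\p^1$, so we get a $\gamma$-equivariant homomorphism
\[
\CA\to QH^*_{\BC^*}(\p^1)\otimes\BK=\BK[p]/(p(p-t)-y).
\]
The images of $P_\sH$ and $P_\sS$ are orthogonal projectors of rank one. They are thus the two primitive idempotents of the target, which $\gamma$ exchanges. So the primitive idempotents $\gamma(P_\sH)$ and $P_\sS$ of $\CA$ have non-zero product, and they coincide.
\end{proof}

\subsection{Comparison of the two blocks}

\begin{proposition}\label{conj}
For every swap $\gamma$ there is a sign $\epsilon$ such that, for all stable $(g,k,\beta)$ with $k\geq1$,
\[
\gamma\big(\Omega^\sH_{g,k,\beta}(q_+)\big)=\Big(\sum_\mu\epsilon^{\age(\mu)}\Lambda_\mu\Big)^{\otimes k}\Omega^\sS_{g,k,\beta}(u_-).
\]
\end{proposition}

\begin{proof}
By \eqref{poly} and Proposition \ref{loc},
\[
(\gamma A,\gamma E)\,\gamma\Theta=\gamma\Omega^W=\Omega^W=(A,E)\Theta .
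\]
Hence $\gamma\Theta=(A',E')\Theta$ with $A'_0=(\gamma A_0)^{-1}A_0$. Lemma \ref{idem} says that $\mathrm{pr}_\sH A_0'=A_0'\mathrm{pr}_\sS$. The theory $(A_0')^{-1}\gamma\Theta$ is therefore split with respect to $I\sS$ and its complement. By Lemma \ref{split}(1), $\gamma\Theta^\sH$ is a graph sum of $\Theta^\sS$ alone.

We pass to leading terms, using Lemmas \ref{semismall} and \ref{lead} and Proposition \ref{blocks}. This gives
\[
\gamma\big(\Omega^\sH_{g,k,\beta}(q_+)\big)=\kappa^{g-1}\Big(\sum_\mu c_\mu\Lambda_\mu\Big)^{\otimes k}\Omega^\sS_{g,k,\beta}(u_-)
\]
for constants $\kappa,c_\mu\in\BK^*$ independent of $(g,k,\beta)$. We find them from $g=0$ and $\beta=0$.

Over $X^{\mathrm{sm}}$, both classes are fundamental classes. Taking $k=3$ and $k=4$ gives $\kappa=c_{(1^n)}^3=c_{(1^n)}^4$, so $\kappa=c_{(1^n)}=1$. Next restrict to a fibre over $Y$. Three-point invariants with a unit insertion are the pairings, and $L$ is an isometry, so $c_\mu^2=1$. Lemma \ref{join} gives $c_{(2,1^{n-2})}c_\mu c_\nu=1$ whenever $\nu$ is obtained from $\mu$ by joining two parts. By induction on the age, $c_\mu=\epsilon^{\age(\mu)}$ with $\epsilon=c_{(2,1^{n-2})}$.
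\end{proof}

\section{Proof of Theorems \ref{ring}, \ref{main} and \ref{cycles}}

\subsection{Rationality}
Assume $k\geq1$. Choose a sector $\mu^j$ at each marking and a linear form on the homology of the corresponding part of $M_{g,k,\beta}\times_{X^k}(I\sS)^k$. Applying the form to $(\Lambda^{-1})^{\otimes k}\Omega^\sH_{g,k,\beta}(q)$ and to $\Omega^\sS_{g,k,\beta}(u)$ gives series $\phi(q)$ and $\chi(u)$. We call $(\phi,\chi)$ a \emph{pair of age} $s=\sum_j\age(\mu^j)$. Pairs have three properties.
\begin{enumerate}
\item[(a)] For every swap, $\gamma(\phi(q_+))=\epsilon^s\chi(u_-)$. This is Proposition \ref{conj}.
\item[(b)] We have $\chi(-u)=(-1)^s\chi(u)$. Indeed, the product of the monodromies at the markings is an even permutation.
\item[(c)] The series $(-q\phi',i\chi')$ form a pair of age $s+1$. To see this, add a marking, insert $-D$ or $L(-D)=i\tw$ there, and use the divisor equation on $\sH$.
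\end{enumerate}

If $\gamma$ is a swap and $\sigma\in\Aut(\BK/\BF(p_+))$, then $\gamma\sigma$ is a swap. By (a), $\sigma$ fixes $\phi(q_+)^2$, and it fixes $\phi(q_+)$ when $s$ is even. These elements therefore lie in $\BF(p_+)$. They also lie in $\BC(\!(w^2)\!)$. By Lemma \ref{series}, they are rational functions of $w^2=q_+/(1+q_+)^2$.

So $\phi^2$ is always rational in $q$, and $\phi$ is rational for even $s$. For odd $s$, the derivative $\phi'$ is rational by (c). Then either $\phi$ is constant or $\phi=(\phi^2)'/2\phi'$. In all cases $\phi\in\BC(q)$.

\subsection{Poles}
Let $\CB\subset\BK$ be the $\CR_0[p_+]$-algebra generated by $t^{-1}$, $r_+$ and the coordinates of $A_0^{-1}$, $\vartheta_3^{\pm1}$ and $\vartheta_4^{-1}$. It is finitely generated. By \eqref{poly}, the theory $A_0^{-1}\Omega^W$ is defined over $\CB$.

The splitting axiom for $W$ expresses $\theta_{k+1}$ as the contraction of $\theta_k$ and $\theta_3$ with a correspondence independent of $k$. Hence $\vartheta_{k+1}=\vartheta_k\vartheta_3^{-1}\vartheta_4$, and all $\vartheta_k^{-1}$ are defined over $\CB$. Apply Lemma \ref{split}(2) to $\sH$ and its complement. The block diagonal pair does not change the leading term of $\Theta^\sH$, by Lemma \ref{lead}. Proposition \ref{blocks} then gives $\phi(q_+)\in\CB$ for every pair.

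By generic freeness \cite[Tag 051T]{St}, there is a non-zero $\delta\in\CR_0[p_+]$ such that $\CB[\delta^{-1}]$ is free, hence faithfully flat, over $\CR_0[p_+,\delta^{-1}]$. Therefore
\[
\phi(q_+)^2\in\CB\cap\BF(p_+)\subset\CR_0[p_+,\delta^{-1}].
\]
The element $\delta$ does not depend on the pair. By Lemma \ref{series}, the poles of all the functions $\phi$ form a finite set $\Pi$.

\subsection{Change of variables}
Fix a swap $\gamma$. By \eqref{mirror},
\[
\frac{(1+\gamma q_+)^2}{\gamma q_+}=\frac{p_-^2}{\eta^2}=2-2\cos u_- ,
\]
so $\gamma q_+=-e^{\pm iu_-}$. Since $\phi$ is rational, $\gamma(\phi(q_+))=\phi(\gamma q_+)$. The substitution $u\mapsto u_-$ is injective on $\BC(\!(u)\!)$. Thus (a) and (b) give one sign $\varsigma$ such that
\[
\phi(-e^{iu})=\varsigma^s\chi(u)
\]
for every pair. In particular, $-1\notin\Pi$.

Applying $i\partial_u$ and comparing with the same identity for the pair in (c) gives $\varsigma^s\chi'=\varsigma^{s+1}\chi'$. If $\varsigma=-1$, every $\chi$ is therefore constant, and it vanishes for odd $s$ by (b). In either case,
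\[
\phi(-e^{iu})=\chi(u).
\]
This proves Theorem \ref{cycles} for $k\geq1$.

The classes with $k=0$ are recovered from those with $k=1$, in the same way on both sides. For $\beta\neq0$, insert an ample class from $X$ and use the divisor equation. For $\beta=0$ and $g\geq2$, insert $\bar\psi_1$ and divide by $2g-2$. This completes the proof of Theorem \ref{cycles}.

Theorem \ref{main} follows by taking $Y$ to be a point and integrating $\lambda_1\otimes\dots\otimes\lambda_k$. Theorem \ref{ring} is its case $g=0$, $k=3$, $u=0$. \qed

\subsection{Proof of Corollary \ref{K3}}
Reduced invariants are constant in families in which $\beta$ stays algebraic. So we may assume that $S$ has a polarisation not proportional to $\beta$. Let $\sigma$ be a symplectic form on $S$. There is then a polarised family $\mathcal S\to Y$ over a smooth curve, with fibre $S$ at a point $0$, whose Kodaira--Spencer class $\kappa$ satisfies $\int_\beta\kappa\lrcorner\,\sigma\neq0$.

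The class $\beta$ is not algebraic on nearby fibres. Hence the maps of class $\beta$ to $X_0$ form an open and closed subset of the space of maps to fibres of $X$. Over this subset, the relative virtual classes of $\sH$ and $\sS$ are the reduced classes, by the argument of \cite{MP}. Indeed, for either target, the composite
\[
T_0Y\to H^1(C,f^*T)\to\BC
\]
of the Kodaira--Spencer and semiregularity maps is $\int_\beta\kappa\lrcorner\,\sigma\neq0$. So the relative moduli space lies scheme-theoretically over $0$, and $T_0Y$ cancels the trivial summand of the obstruction theory. Restricting Theorem \ref{cycles} to this subset and integrating proves the corollary. \qed

\end{document}
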